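\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\ovl}[1]{\overline{#1}}
\newcommand{\tld}[1]{\widetilde{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\soc}{soc}
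\DeclareMathOperator{\pr}{pr}

\title{On the wildness of smooth mod $p$ representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a nonarchimedean local field of residue characteristic $p$. Suppose that $n\geq2$ and $(n,F)\neq(2,\Q_p)$. We show that the module category of any countable locally finite-dimensional $\ovl\F_p$-algebra is equivalent to a full subcategory of the smooth $\ovl\F_p$-representations of $\GL_n(F)$ which is closed under subquotients. In particular, the irreducible representations admit no Borel classification. The same holds for most split groups with connected center. For $n=2$ and $p>2$ we also embed the modules over any finitely generated algebra, in such a way that finite-dimensional simple modules become irreducible admissible supersingular representations.
\end{abstract}

\maketitle

\section{Introduction}

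Let $F$ be a nonarchimedean local field of residue characteristic $p$. Bernstein \cite{Bernstein} proved that reductive groups over $F$ are tame: their irreducible smooth complex representations are admissible, and the groups are of type I. This is what makes a classification of these representations possible. Over $k=\ovl\F_p$, the irreducible representations of $\GL_2(\Q_p)$ are classified and are admissible \cite{BL,Br03,Berger}. For general groups, \cite{AHHV} reduces the classification of the irreducible admissible representations to that of the supersingular ones. These are not understood, and already for $\GL_2$ there are far more of them than there are Galois representations to match them \cite{BP}.

Le \cite{Le} answered a question of \cite{AHHV2} by constructing nonadmissible irreducible representations of $\GL_2(\Q_{p^3})$. His construction was extended in \cite{GS,GLS,Le2,Huang,LS}. For $p>7$, $n\geq 2$ and $F\neq\Q_p$, it is now known that $\GL_n(F)$ has irreducible representations without central character, and irreducible representations whose endomorphisms form any given countable division algebra \cite[Theorem 1.1]{LS}. These examples all come from the tree of $\GL_2(F)$, followed by parabolic induction, so none of them concerns $\GL_n(\Q_p)$. Behind them lies the question of whether the irreducible representations can be classified at all. We show that they cannot.

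Call a $k$-algebra \emph{locally finite} if it is the union of an increasing sequence of finite-dimensional unital subalgebras.

\begin{thm}\label{thm:main}
Let $G$ be the group of $F$-points of a split connected reductive group with connected center which is not a torus. If $F=\Q_p$, assume that $G$ has a Levi subgroup of type $A_2$. Let $B$ be a locally finite $k$-algebra. Then there is a smooth $G$-representation $\Pi$ with a commuting right action of $B$ such that
\begin{enumerate}
\item the functor $\Phi(U)=\Pi\otimes_BU$ from $B$-modules to smooth $G$-representations is exact and fully faithful; and
\item $U'\mapsto\Phi(U')$ is a bijection from the submodules of $U$ to the subrepresentations of $\Phi(U)$.
\end{enumerate}
\end{thm}

\noindent Thus $\Phi$ takes simple modules to irreducible representations, and the representation theory of every finite-dimensional algebra occurs, with its submodule lattices, inside that of $G$. An infinite tensor product of matrix algebras gives the following, as in Glimm's theorem on $C^*$-algebras \cite{Glimm}. Fix a countable dense subgroup $G_0\subset G$. An irreducible smooth representation with a chosen nonzero vector is determined by the annihilator of that vector in $k[G_0]$. This is a point of the compact metrizable space of subsets of $k[G_0]$.

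\begin{cor}\label{cor:borel}
For $G$ as above, there is a continuous family $(\pi_\xi,v_\xi)$ of pointed smooth absolutely irreducible representations, indexed by $\xi\in\{0,1\}^\N$, such that $\pi_\xi\cong\pi_{\xi'}$ if and only if $\xi$ and $\xi'$ differ in finitely many places. Hence no Borel map to a standard Borel space is a complete isomorphism invariant of irreducible smooth representations.
\end{cor}

\noindent For $\GL_n(F)$ the hypothesis is that $n\geq2$ and $(n,F)\neq(2,\Q_p)$. It is optimal, since the excluded groups have only countably many irreducible representations. There is no condition on $p$. For $\GL_2(F)$ and $\GL_3(\Q_p)$, the irreducible representations $\Phi(U)$ can be taken to have supersingular Hecke eigenvalues (Remark \ref{rmk:ss}).

One might hope that admissibility restores order. For $\GL_2$ it does not.

\begin{thm}\label{thm:adm}
Let $p>2$ and $F\neq\Q_p$, and let $A$ be a finitely generated $k$-algebra. There is a fully faithful functor $\Lambda$ from $A$-modules to smooth representations of $\GL_2(F)$ such that $\Lambda(U)$ is irreducible if and only if $U$ is simple, and admissible if and only if $U$ is finite-dimensional. The irreducible representations $\Lambda(U)$ are supersingular.
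\end{thm}

\noindent So the classification of the irreducible admissible supersingular representations of $\GL_2(F)$ contains that of the finite-dimensional simple modules over every finitely generated algebra.

We do not treat nonsplit groups, or the types $B_2$ and $G_2$ over $\Q_p$. The representations in Theorem \ref{thm:main} are not claimed to be admissible or, for larger groups, supersingular.

The proof of Theorem \ref{thm:main} uses no diagrams. In \S\ref{sec:self} we find a representation $X$ which embeds in each of its nonzero subrepresentations and has $X\oplus X$ as a subquotient. The two copies of $X$ come from the first cohomology of a unipotent radical $N$, on which certain terms of the Hecke operators act nilpotently as soon as $N\neq\Q_p$. For $\GL_2(F)$ this computation is close to those of Schraen and Wu \cite{Schraen,Wu}. For $\GL_3(\Q_p)$ we combine it with a freeness theorem of Gro\ss e-Kl\"onne \cite{GK}. In \S\ref{sec:con} we use $X$ to impose infinitely many relations on a vector, one at a time, without ever killing it. Theorem \ref{thm:adm} is proved in \S\ref{sec:adm}. There irreducibility comes from control of the $\GL_2(\cO)$-socle, an idea of \cite{Paskunas,BP} which \cite{Le} carried over to infinite dimension. The new point is that the relations of a supersingular representation, which are infinite in number by \cite{Hu,Schraen,Wu}, can be deformed into the arrows of a quiver.

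\subsection{Notation}
Let $\cO$ be the ring of integers of $F$, $\varpi$ a uniformizer, and $\F_q$ the residue field. Representations are smooth and over $k=\ovl\F_p$ unless we say otherwise. We write $\ind$ for compact induction, $[g,v]$ for its standard generators, and $\Ind$ for smooth induction. A \emph{weight} is an irreducible representation of a hyperspecial maximal compact subgroup. We write $V\succeq W$ if $W$ is isomorphic to a subquotient of $V$.

\section{Self-similar representations}\label{sec:self}

\begin{defn}\label{def:self}
Let $X$ be a nonzero $G$-representation with an endomorphism $t$, such that $X$ is torsion-free over $k[t]$ and finitely generated over $k[G][t]$. We say that $X$ is \emph{generically irreducible} if
\begin{enumerate}
\item[(a)] $X\otimes_{k[t]}k(t)$ is irreducible over $k(t)$, with endomorphism ring $k(t)$; and
\item[(b)] for every $m$, each nonzero subrepresentation of $X^{m}$ contains a nonzero $t$-stable subrepresentation.
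\end{enumerate}
We say that $X$ is \emph{self-similar} if in addition $X/t^mX\succeq X\oplus X$ for some $m$.
\end{defn}

If $X$ is generically irreducible, then every nonzero subrepresentation of $X$ contains $g(t)X\cong X$ for some nonzero polynomial $g$. In particular any two nonzero subrepresentations intersect nontrivially.

\begin{thm}\label{thm:self}
Every $G$ as in Theorem \ref{thm:main} has a self-similar representation.
\end{thm}

In this section let $n=2$ if $F\neq\Q_p$ and $n=3$ if $F=\Q_p$. Choose a standard Levi subgroup $L\subset G$ of type $A_{n-1}$. Its center is a split torus, so $L$ surjects onto $\ovl G=\PGL_n(F)$. Most of the work takes place on $\ovl G$.

\subsection{Hecke operators and cohomology}

Let $K=\PGL_n(\cO)$. For $1\leq i\leq n-1$ let $z_i=\mathrm{diag}(\varpi,\dots,\varpi,1,\dots,1)$, with $i$ entries $\varpi$. Fix $i$ and put $z=z_i$. If $n=3$, put $i'=3-i$. The outer automorphism of $\PGL_3$ exchanges the two choices of $i$.

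Let $M$ be the Levi subgroup with center containing $z$, of semisimple rank $n-2$, and let $P=MN$ and $P^-=MN^-$ be the upper and lower block triangular parabolics. So $M$ is $F^\times$ or $\GL_2(\Q_p)$, and $N$ is $F$ or $\Q_p^2$. Put
\[
K_M=K\cap M,\quad N_0=K\cap N,\quad N_m=z^mN_0z^{-m},\quad \cP^-=K\cap zKz^{-1}.
\]
If $\sigma$ is a weight of $K$, then $\tau=\sigma^{N_0}$ is a weight of $K_M$ and maps isomorphically to the $(N^-\cap K)$-coinvariants of $\sigma$. This gives a projection $\pr:\sigma\to\tau$. Call $\sigma$ \emph{regular} if its highest weight $\lambda$ has $\lambda_i\neq\lambda_{i+1}$. Every $\tau$ comes from a unique regular $\sigma$. The endomorphism ring of $V_\sigma=\ind_K^{\ovl G}\sigma$ is $k[T_1,\dots,T_{n-1}]$, where
\begin{equation}\label{eqn:T}
T_i[1,v]=\sum_{\kappa\in K/\cP^-}[\kappa z,\pr(\kappa^{-1}v)].
\end{equation}
If $n=3$, the endomorphism ring of $\ind_{K_M}^M\tau$ is $k[z^{\pm1},T_M]$, where $T_M$ is the standard operator supported on $K_Mz_{i'}K_M$. We put
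\[
\pi_\tau=\ind_{K_M}^M\tau\quad(n=2),\qquad \pi_\tau=(\ind_{K_M}^M\tau)/T_M\quad(n=3).
\]

For a $\ovl G$-representation $W$, let
\[
\cR^j(W)=\varinjlim_{m\to-\infty}H^j(N_m,W),
\]
with corestriction as the transition maps. This is a $\delta$-functor with values in smooth $M$-representations, a variant of Emerton's derived ordinary parts \cite{Emerton}. We write $\cR_i^j$ when $i$ matters. The Iwasawa decomposition and Shapiro's lemma give
\[
\cR^j(V_\sigma)=\ind_{K_M}^MH^j(N_0,\sigma).
\]
Also $\cR^0(W)=W^{N_0}[h^{-1}]$, where $hw=\sum_{u\in N_0/N_1}uzw$, and $z$ acts on it as $h$.

We use the following known results.
\begin{enumerate}
\item[(F1)] On $\Hom(V_\sigma,V_{\sigma'})$ the functor $\cR^0$ is the partial Satake transform, and it is injective. We have $\cR^0(T_i)=z$ and, if $n=3$, $\cR^0(T_{i'})=T_M$. See \cite[\S\S2, 6]{Herzig} and \cite{HV}.
\item[(F2)] Let $\sigma$ be regular. For $v\in\tau$ we have $\pr(\kappa^{-1}v)=0$ unless $\kappa\in N_0\cP^-$. There is an isomorphism $V_\sigma[T_i^{-1}]\cong\Ind_{P^-}^{\ovl G}\ind_{K_M}^M\tau$, under which the Hecke operators act through their Satake transforms. See \cite[\S\S2, 3]{Herzig} and \cite{HV}.
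\item[(F3)] Let $n=3$. Then $\pi_\tau$ is free over $k[z^{\pm1}]$, and $\pi_\tau\otimes k(z)$ is absolutely irreducible, admissible and supersingular. If $i=2$ and $\tau$ has highest weight $(\lambda_1,\lambda_2,\lambda_3)$, then $\pi_\tau$ also contains the weight with highest weight $(\lambda_2,\lambda_1-p+1,\lambda_3)$. The operator $T_M$ kills every weight in $\pi_\tau$. This is \cite{BL,Br03}, after an unramified twist.
\item[(F4)] $V_\sigma$ is free over its endomorphism ring if $n=2$ \cite{BL}, or if $n=3$ and the highest weight of $\sigma$ satisfies $\lambda_1-\lambda_3\leq p-2$ \cite[Theorem 1.1]{GK}.
\end{enumerate}

\begin{lemma}\label{lemma:lift}
Let $\sigma$ be regular and let $\varphi:\ind_{K_M}^M\tau\to\cR^0(W)$ be an $M$-map. Then there is $f:V_\sigma\to W$ with $\cR^0(f)=z^m\varphi$ for some $m$. If $n=3$ and $\varphi T_M=0$, we can arrange that $fT_{i'}=0$.
\end{lemma}
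\begin{proof}
After multiplying by a power of $z$, we lift $\varphi|_\tau$ to a $K_M$-map $\varphi_0:\tau\to W^{N_0}$. Let $J_m$ be the group generated by $N_0$, the first congruence subgroup of $K_M$, and the $m$th congruence subgroup of $N^-\cap K$. For $m\geq2$ and $w$ fixed by $J_m$, the vector $hw$ is the trace of $zw$ from $zJ_mz^{-1}$ to $J_{m-1}$. After applying a power of $h$, we may therefore assume that $J_1$ fixes $\varphi_0(\tau)$. Then $z\varphi_0$ is $\cP^-$-equivariant, where $\cP^-$ acts on $\tau$ through its Levi quotient. Put
\[
f([1,v])=\sum_{\kappa\in K/\cP^-}\kappa z\varphi_0(\pr(\kappa^{-1}v)).
\]
By (F2), $f=h\varphi_0$ on $\tau$, which proves the first claim. In the same way $f'T_i=hf'$ on $\tau$ for any $f':V_\sigma\to W$. If $\varphi T_M=0$, then $\cR^0(fT_{i'})=0$, so a power of $h$ kills $fT_{i'}(\tau)$. Hence $fT_i^lT_{i'}=0$ for some $l$, and we replace $f$ by $fT_i^l$.
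\end{proof}

\subsection{Basic representations}

Choose an unramified character $\eta$ of $L$ with $\eta(\beta^\vee(\varpi))\neq1$ for all simple roots $\beta$ of $G$ which are not roots of $L$. This is possible because the simple coroots are linearly independent and $k$ is infinite. Let $Q^-$ be the lower parabolic of $G$ with Levi factor $L$. Put
\[
Y_\tau=\Ind_{P^-}^{\ovl G}\pi_\tau,\qquad Y=\Ind_{Q^-}^G(Y_\tau\otimes\eta),
\]
and let $t$ be the endomorphism of either one induced by the action of $z$ on $\pi_\tau$.

\begin{lemma}\label{lemma:generic}
Every nonzero finitely generated $k[G][t]$-submodule of $Y$ is generically irreducible. The same holds for $Y_\tau$ and $\ovl G$. If $n=3$, then $fT_{i'}=0$ for every $f:V_\sigma\to Y_\tau$.
\end{lemma}
\begin{proof}
The case of $Y_\tau$ is the case $G=L=\ovl G$. Let $M'\subset L$ be the preimage of $M$, so that $Y$ is parabolically induced from the representation $\pi_\tau\otimes\eta$ of $M'$. Over an algebraic closure of $k(t)$, the latter is irreducible, admissible and supersingular. By \cite[Theorem 1 and II.7]{AHHV}, its induction is irreducible and admissible provided that $\beta^\vee(F^\times)$ acts nontrivially for each simple root $\beta$ which is not a root of $M'$. If $\beta^\vee$ is not central in $M'$, this holds because the root subgroups of $M'$ act nontrivially. If it is central, then $\beta^\vee(\varpi)$ acts by $t^2$ when $\beta$ is a root of $L$, and by $t^e\eta(\beta^\vee(\varpi))$ for some $e\in\Z$ otherwise. Neither is $1$. This proves (a).

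A nonzero subrepresentation of $Y^m$ contains a weight. By Frobenius reciprocity, the Hecke algebra of that weight acts on its multiplicity space in $Y^m$ through the partial Satake transform for $M'$. The image of this transform contains every dominant central element of $M'$ of the form $\mu(\varpi)$, with $\mu$ a cocharacter (\cite[\S2]{Herzig}, \cite{HV}). Since the center of $G$ is connected, one such element lifts $z$, and it acts by a nonzero multiple of $t$. So the subrepresentation generated by the weight is $t$-stable, which proves (b). The last claim follows in the same way from (F1) and (F3).
\end{proof}

The \emph{basic} representations of $\ovl G$ are the following, with $t=T_i$:
\begin{itemize}
\item for $n=2$, the representations $X_{\sigma,1}=V_\sigma$ with $\sigma$ regular;
\item for $n=3$, the representations $X_{\sigma,i}=V_\sigma/T_{i'}V_\sigma$ with $\lambda_1-\lambda_3\leq p-2$ and $i\in\{1,2\}$.
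\end{itemize}
There are finitely many of them. By (F4), $t$ is injective on each.

\begin{lemma}\label{lemma:basic}
\begin{enumerate}
\item $X_{\sigma,i}$ embeds in $Y_\tau$ compatibly with $t$. In particular it is generically irreducible.
\item Every nonzero subrepresentation of $X_{\sigma,i}$ has $\cR_i^0\neq0$. If $n=3$, then $\cR_i^0(X_{\sigma,i'})=0$.
\item If $\cR_i^0(W)$ contains some $\pi_\tau$, then $W$ contains some $X_{\sigma,i}$. If $n=2$, we can arrange that $\cR^0(X_{\sigma,1})$ is the given copy of $\pi_\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For regular $\sigma$ this follows from (F2). Otherwise $n=3$. Let $\tld\sigma$ be the regular weight with the same $\tau$. Formula (\ref{eqn:T}) defines maps $\gamma:V_\sigma\to V_{\tld\sigma}$ and $\gamma':V_{\tld\sigma}\to V_\sigma$. Their images under $\cR^0$ are supported on the double cosets of the Weyl conjugates of $z$, and so are congruent to $z$ modulo $T_M$. By (F1), $\gamma$ and $\gamma'$ commute with $T_1$ and $T_2$, and $\gamma'\gamma\equiv T_i^2$ modulo $T_{i'}$. As $T_i$ is injective on $X_{\sigma,i}$, the map $\gamma$ embeds $X_{\sigma,i}$ in $(V_{\tld\sigma}/T_{i'})[T_i^{-1}]=Y_\tau$.

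(2) A nonzero subrepresentation contains a copy of $X_{\sigma,i}$, and $\cR^0_i(X_{\sigma,i})$ contains $\pi_\tau$. If $\cR_i^0(X_{\sigma,i'})\neq0$, it contains a weight of $K_M$. Lemma \ref{lemma:lift} then gives $f:V_{\sigma'}\to X_{\sigma,i'}$ with $\cR_i^0(fT_i)=z\cR_i^0(f)\neq0$. This contradicts (1) and the last claim of Lemma \ref{lemma:generic}, both applied to $i'$.

(3) We are given $\varphi:\ind_{K_M}^M\tau\to\cR^0(W)$ which factors through $\pi_\tau$ and is killed by no nonzero polynomial in $z$. If $n=3$, say $i=2$, and write the highest weight of $\tau$ as $\lambda$ with $0\leq\lambda_2-\lambda_3\leq p-2$. If $\lambda_1-\lambda_3\geq p-1$, use (F3) to replace $\lambda$ by $(\lambda_2,\lambda_1-p+1,\lambda_3)$. So in all cases we may assume that $\tau=\sigma^{N_0}$ with $X_{\sigma,i}$ basic. Apply Lemma \ref{lemma:lift} to the regular weight above $\tau$, and compose with $\gamma$ if $\sigma$ is not regular. We get $f:V_\sigma\to W$ which factors through $X_{\sigma,i}$ and has $\cR^0(f)=z^m\varphi$ for some $m$. If $f$ were not injective on $X_{\sigma,i}$, it would kill $g(t)X_{\sigma,i}$ for some $g\neq0$. Then $g(z)\varphi=0$, a contradiction.
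\end{proof}

\subsection{The first cohomology}

Let $X_{\sigma,i}$ be basic and put $\sH=H^1(N_0,\sigma)$. By (\ref{eqn:T}), the endomorphism $\cR^1(T_j)$ of $\ind_{K_M}^M\sH$ is supported on the $K_M$-double cosets of the Weyl conjugates of $z_j$. The conjugates central in $M$ are $z$, for $j=i$, and $z^{-1}$, for $j=n-i$. Write the corresponding terms as $z\alpha$ and $z^{-1}\beta$, with $\alpha,\beta\in\End_{K_M}(\sH)$.

\begin{lemma}\label{lemma:nilp}
The map $\alpha$ is locally nilpotent, and $\beta^3=0$. If $n=2$, then $\beta\alpha=0$.
\end{lemma}
\begin{proof}
The terms of $T_i[1,v]$ supported on $NzK$ are $[uz,\pr(u^{-1}v)]$ for $u\in N_0/N_1$. So $\alpha$ is the composite
\[
H^1(N_0,\sigma)\xrightarrow{\mathrm{res}}H^1(N_1,\sigma)\xrightarrow{\pr}\Hom(N_1,\tau)\cong\Hom(N_0,\tau)\to H^1(N_0,\sigma).
\]
Hence $\alpha^{m+1}$ factors through the restriction $\Hom(N_0,\tau)\to\Hom(N_m,\tau)$, which kills any given homomorphism for large $m$.

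The only term of $T_{n-i}[1,v]$ supported on $Nz^{-1}K$ is $[z^{-1},v']$, where $v'$ is the image of $v$ under the projection $\sigma\to\sigma_{N_0}\cong\sigma^{N^-\cap K}\subset\sigma$. So $\beta$ is the composite
\[
H^1(N_0,\sigma)\to\Hom(N_0,\sigma_{N_0})\cong\Hom(N_1,\sigma_{N_0})\to H^1(N_1,\sigma)\xrightarrow{\mathrm{cores}}H^1(N_0,\sigma).
\]
Corestriction commutes with $\sigma\to\sigma_{N_0}$. Hence $\beta^3$ factors through the corestriction $\Hom(N_2,\sigma_{N_0})\to\Hom(N_0,\sigma_{N_0})$. This is composition with the transfer $N_0\to N_2$, that is, with multiplication by $[N_0:N_2]=q^{2(n-1)}$. Since $N\neq\Q_p$, we have $q^{2(n-1)}\in p\varpi^2\cO$. So the transfer lands in $pN_2$, and $\beta^3=0$. Finally, if $n=2$, then $\tau\to\sigma_{N_0}$ is zero because $\sigma$ is regular.
\end{proof}

\begin{lemma}\label{lemma:H}
If $n=2$, then $\dim\sH\geq2$. If $n=3$, then $\sH$ is a weight of $K_M$.
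\end{lemma}
\begin{proof}
Let $\mathfrak m$ be the maximal ideal of $k[[N_0]]$, and first let $n=2$. If $F$ has characteristic $p$, then $N_0=\F_q\times N_1$ with $N_1$ acting trivially. So $\sH$ contains the infinite-dimensional space $\Hom(N_1,\tau)$. Otherwise $k[[N_0]]$ is a power series ring in $[F:\Q_p]\geq2$ variables. As $\dim\tau=1$, the dual of $\sigma$ is $k[[N_0]]/\mathfrak a$ for an $\mathfrak m$-primary ideal $\mathfrak a$, and $\sH$ is dual to $\mathfrak a/\mathfrak m\mathfrak a$. By Krull's theorem $\mathfrak a$ needs at least two generators.

Let $n=3$ and, say, $i=2$. The weights of $\sigma$ lie in $\lambda_1-\lambda_3+1\leq p-1$ layers for the grading defined by $z$, so $\mathfrak m^{p-1}\sigma=0$. Thus $\sH$, which is $\Hom_{N_0}(\mathfrak m,\sigma)$ modulo the image of $\sigma$, depends only on $\sigma$ as a module over $k[[N_0]]/\mathfrak m^p$. Let $\mathfrak n$ be the Lie algebra of $N$ over $k$. The truncated exponential identifies $k[[N_0]]/\mathfrak m^p$ with $\mathrm{Sym}(\mathfrak n)/(\mathfrak n)^p$, compatibly with $K_M$ and with the actions on $\sigma$. So $\sH=H^1(\mathfrak n,\sigma)$, which is an algebraic representation of $M$ over $k$.

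Since $\lambda$ lies in the closed bottom alcove, $\sigma$ has the Weyl character \cite[II.5.6]{Jantzen}. The groups $H^0(\mathfrak n,\sigma)$ and $H^2(\mathfrak n,\sigma)$ are irreducible for $M$ with restricted highest weights \cite[II.2.11]{Jantzen}, so they also have the same characters as in characteristic zero. By the Euler characteristic, so does $H^1(\mathfrak n,\sigma)$. By Kostant's theorem this is the Weyl character for $M$ of highest weight $(\lambda_1,\lambda_3-1,\lambda_2+1)$. As $\lambda_1-\lambda_3+1\leq p-1$, it is the character of a weight.
\end{proof}

\begin{prop}\label{prop:branch}
For every basic $X$ there are basic $X'$ and $X''$ and an integer $m$ with $X/t^mX\succeq X'\oplus X''$.
\end{prop}
\begin{proof}
Let $n=2$. By Lemma \ref{lemma:nilp}, $\cR^1(t)=z\alpha+z^{-1}\beta$ is locally nilpotent. As $\cR^0(t)=z$ is bijective, the connecting map identifies $\cR^0(X/t^mX)$ with the kernel of $\cR^1(t)^m$. Choose a two-dimensional $K_M$-subrepresentation $\sH'\subset\sH$ and a stable line $\chi\subset\sH'$. For large $m$, the representation $W=X/t^mX$ has $\cR^0(W)\supset\ind\sH'$. By Lemma \ref{lemma:basic}(3), $W$ contains a basic $X_1$ with $\cR^0(X_1)=\ind\chi$.

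Put $W'=W/t^lX_1$ with $l$ large, and consider the connecting map $\delta:\cR^0(W')\to\cR^1(t^lX_1)$. Its kernel is $\cR^0(W)/\ind\chi$, which contains $\ind(\sH'/\chi)$. On the other hand, $\delta$ is injective on $\cR^0(X_1/t^lX_1)$, which contains $\ind\chi'$ for some character $\chi'$ by the previous paragraph. So $\cR^0(W')$ contains $\ind(\sH'/\chi)\oplus\ind\chi'$. By Lemma \ref{lemma:basic}(3), these summands come from basic subrepresentations $X',X''\subset W'$. Then $\cR^0(X'\cap X'')=0$, so $X'\cap X''=0$ by Lemma \ref{lemma:basic}(2).

Let $n=3$. Then $X/tX$ is $Z=V_\sigma/(T_1,T_2)V_\sigma$. Fix either $i$. By Lemmas \ref{lemma:nilp} and \ref{lemma:H}, $\alpha=\beta=0$. So each of $\cR_i^1(T_1)$ and $\cR_i^1(T_2)$ has the form $cz^eT_M$ with $c\in k$. Apply $\cR_i^\bullet$ to the exact sequences
\[
0\to V_\sigma\xrightarrow{T_i}V_\sigma\to X_{\sigma,i'}\to0,\qquad
0\to X_{\sigma,i'}\xrightarrow{T_{i'}}X_{\sigma,i'}\to Z\to0.
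\]
Since $\cR_i^0(X_{\sigma,i'})=0$, the map $\cR_i^1(T_i)$ is injective. Its cokernel is therefore $\pi_\sH$. This is a subrepresentation of $\cR^1_i(X_{\sigma,i'})$ killed by $T_{i'}$. The second sequence identifies $\cR_i^0(Z)$ with the kernel of $T_{i'}$ on $\cR_i^1(X_{\sigma,i'})$. So $\cR_i^0(Z)\supset\pi_\sH$, and $Z$ contains some $X_{\sigma_i,i}$ by Lemma \ref{lemma:basic}(3). By Lemma \ref{lemma:basic}(2), $X_{\sigma_1,1}\cap X_{\sigma_2,2}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:self}]
Choose a basic $X_0$ for which the finite set of basic subquotients of $X_0$ is minimal. Let $X'$, $X''$ and $m$ be given by Proposition \ref{prop:branch}. By minimality $X'\succeq X_0$ and $X''\succeq X_0$. So $X_0$ is a self-similar representation of $\ovl G$.

Embed $X_0$ in $Y_\tau$ and put $X_1=\Ind_{Q^-}^G(X_0\otimes\eta)\subset Y$. Parabolic induction is exact, so $X_1/t^mX_1\succeq X_1\oplus X_1\supset S\oplus S$, where $S\subset X_1$ is any nonzero finitely generated subrepresentation. Let $X\subset X_1$ be the $k[G][t]$-span of $S$ and of lifts of finitely many generators of this subquotient $S\oplus S$. Then $X/t^mX\succeq S\oplus S$. By Lemma \ref{lemma:generic}, $X$ is generically irreducible. Hence $S$ contains a copy of $X$, and $X$ is self-similar.
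\end{proof}

\section{The construction}\label{sec:con}

Let $X$ be a self-similar representation of $G$, and put $R=k[G]$. Let $\cC$ be the category of representations all of whose finitely generated subrepresentations are subquotients of $X$. Since $X\succeq X^m$ for all $m$, it is closed under subquotients and direct sums. Let $X_1$ and $X_2$ be copies of $X$, and let $J$ be the largest subrepresentation lying in $\cC$ of an injective envelope of $X_1\oplus X_2$. Then $J$ is injective in $\cC$, and $X_1\oplus X_2$ is essential in $J$. Every nonzero subrepresentation of $J$ contains a copy of $X$. Put $E=\End_G(J)$.

As $X/t^mX\succeq X$, there is a nonzero map $X/t^mX\to J$. Restrict it to the last of the subrepresentations $t^eX/t^mX$ on which it is nonzero. This gives a nonzero map
\[
\varepsilon:X\to J\quad\text{with}\quad\varepsilon(tX)=0.
\]

The first lemma lets us separate vectors, and the second lets us make one vector generate another.

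\begin{lemma}\label{lemma:sep}
If $W\subset J$ is a nonzero finite-dimensional subspace, there are $r\in R$ and $\theta\in E$ with $\dim\theta(rW)=1$.
\end{lemma}
\begin{proof}
Let $w_1,\dots,w_m$ be a basis of $W$. The subrepresentation $R(w_1,\dots,w_m)$ of $J^m$ meets $(X_1\oplus X_2)^m$ nontrivially. By Definition \ref{def:self}(b), the intersection contains a nonzero $t$-stable subrepresentation. By (a) and the finite generation of $X$, there are then $g_{j,1},g_{j,2}\in k[t]$, not all zero, such that for each $y\in X$ some $r\in R$ satisfies
\[
rw_j=(g_{j,1}y,g_{j,2}y)\quad\text{for all }j.
\]
Let $t^e$ be the largest power of $t$ dividing all these polynomials. We may assume that the coefficients $c_j$ of $t^e$ in the $g_{j,1}$ are not all zero. Extend $(t^ey,t^ey')\mapsto\varepsilon(y)$ to some $\theta\in E$. Choose $y$ with $\varepsilon(y)\neq0$, and the corresponding $r$. Then $\theta(rw_j)=c_j\varepsilon(y)$.
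\end{proof}

\begin{lemma}\label{lemma:glue}
Let $C$ be a finite-dimensional $k$-algebra, $x\in J$ a nonzero vector, and $w\in J\otimes C$. There is an endomorphism $\theta$ of the $(R,C)$-bimodule $J\otimes C$ such that $R\theta(x\otimes1)$ contains both $\theta(w)$ and a nonzero element of $J\otimes1$.
\end{lemma}
\begin{proof}
Some subrepresentation of $Rx$ surjects onto $X_1\oplus X_2$. Extend this surjection to an element of $E$, and apply it to $x$ and $w$. We may thus assume that $X_1\oplus X_2\subset Rx$.

Since $Rw$ lies in $\cC$, we have $X_1\succeq X\oplus Rw$. So there are a subrepresentation $S\subset X_1$ and a surjection $S\to Rw$ with nonzero kernel. Let $y\in S$ map to $w$. Extend the surjection by zero on $X_2$, then to a map $J\to J\otimes C$, and then $C$-linearly to an endomorphism $\psi$ of $J\otimes C$. The kernel of $\psi$ is essential. So $1-\psi$ is injective, and its image is both essential and injective in $\cC$. Hence $1-\psi$ is bijective.

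Let $e\in E$ be zero on $X_1$ and the identity on $X_2$, and put $\theta=(e\otimes1)(1-\psi)^{-1}$. Then
\[
\theta(y\otimes1-w)=\theta(1-\psi)(y\otimes1)=e(y)\otimes1=0,
\]
and $\theta$ is the identity on $X_2\otimes1$. Since $Rx$ contains $y$ and $X_2$, the lemma follows.
\end{proof}

\begin{lemma}\label{lemma:dense}
Let $x\in J$ be nonzero and let $W\subset J$ be finite-dimensional. There is $\theta\in E$ such that $\theta x\neq0$, $\theta W\subset R\theta x$, and every linear map $\theta W\to k\theta x$ is induced by an element of $R$.
\end{lemma}
\begin{proof}
Applying Lemma \ref{lemma:glue} with $C=k$ to each vector of a basis of $W$ in turn, we may assume that $W\subset Rx$. For $\theta\in E$ with $\theta x\neq0$, let $\mathcal L_\theta\subset W^*$ be the space of forms $c$ for which some $r\in R$ satisfies $r\theta w=c(w)\theta x$ for all $w\in W$. Choose $\theta$ with $\mathcal L_\theta$ of largest dimension, and let $W_0\subset W$ be its annihilator. It suffices to show that $\theta W_0=0$.

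Suppose not. By Lemma \ref{lemma:sep} there are $r\in R$, $\theta_1\in E$, a vector $y\neq0$, and $c\in W^*$ nonzero on $W_0$, with $r\theta_1\theta w=c(w)y$ for $w\in W_0$. By Lemma \ref{lemma:glue} there is $\theta_2\in E$ with $\theta_2y\neq0$ and $\theta_2\theta_1\theta x\in R\theta_2y$. Put $\theta'=\theta_2\theta_1\theta$. Since $\theta_2y\in R\theta'x$, we have $\theta'x\neq0$, and so $\mathcal L_\theta\subset\mathcal L_{\theta'}$. For a suitable $r'\in R$, the map
\[
w\mapsto r'\theta'w-c(w)\theta'x
\]
vanishes on $W_0$ and takes values in $R\theta'x$. It is therefore a sum of maps $w\mapsto c_l(w)r_l\theta'x$ with $c_l\in\mathcal L_\theta$ and $r_l\in R$. Each of these has the form $w\mapsto r_l'\theta'w$ with $r'_l\in R$. So $c\in\mathcal L_{\theta'}$, while $c\notin\mathcal L_\theta$. This contradicts the choice of $\theta$.
\end{proof}

\begin{prop}\label{prop:bimod}
Let $B$ be locally finite. There are a smooth $G$-representation $\Pi$ with a commuting right action of $B$, and a vector $v\in\Pi$, such that
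\begin{enumerate}
\item $\Pi=Rv$;
\item for each finite subset $\Sigma\subset\Pi$ there are finitely many $r_j,s_j\in R$ with $r_ju\in vB$ and $u=\sum_js_jr_ju$ for all $u\in\Sigma$; and
\item for each $B$-module $U$, the map $U\to\Pi\otimes_BU$, $u\mapsto v\otimes u$, is injective.
\end{enumerate}
\end{prop}
\begin{proof}
Write $B=\bigcup_iB_i$ with $B_0=k$, and choose a nonzero $v_0\in J$. The set $Rv_0$ is countable, because $k$ is countable and the stabilizer of $v_0$ has countable index. Enumerate it as $a_1v_0,a_2v_0,\dots$ with $a_l\in R$. We construct vectors $v_i\in J\otimes B_i$, and maps of $(R,B_{i-1})$-bimodules $J\otimes B_{i-1}\to J\otimes B_i$ taking $v_{i-1}$ to $v_i$, such that
\begin{itemize}
\item[(i)] $Rv_i$ contains a nonzero element of $J\otimes1$;
\item[(ii)] there are $r_j,s_j\in R$ with $r_ja_lv_i\in v_iB_i$ and $a_lv_i=\sum_js_jr_ja_lv_i$ for all $l\leq i$; and
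\item[(iii)] $v_iB_i\subset Rv_i$.
\end{itemize}
Start with $v=v_{i-1}$, viewed in $J\otimes B_i$. We apply several bimodule endomorphisms in succession, keeping the names of the vectors involved. Any relation obtained along the way persists.

By (i), $r_0v=x\otimes1$ for some $r_0\in R$ and $x\neq0$. Choose a finite-dimensional $W\subset J$ with $a_lv\in W\otimes B_i$ for $l\leq i$. After applying Lemma \ref{lemma:dense}, we still have $x\neq0$, and $W$ has a basis $(w_j)$ with $w_j=s_j'x$ and $r'_jw_l=\delta_{jl}x$ for suitable $r_j',s_j'\in R$. So for $l\leq i$,
\[
r_j'a_lv\in r_0vB_i\qquad\text{and}\qquad a_lv=\sum_js_j'r_j'a_lv.
\]
Next apply Lemma \ref{lemma:glue} to $x$ and $w=v$. Then (i) holds, and $v=rr_0v$ for some $r\in R$. So (ii) holds with $r_j=rr_j'$ and $s_j=s_j'r_0$. Finally, for each $b$ in a basis of $B_i$, apply Lemma \ref{lemma:glue} to $w=vb$ and to a vector $x$ provided by (i). This preserves (i) and gives (iii). Call the resulting vector $v_i$.

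The direct limit $\Pi^+$ of the $J\otimes B_i$ is an $(R,B)$-bimodule, smooth for $G$. Let $v\in\Pi^+$ be the image of $v_0$, and put $\Pi=Rv$. It is $B$-stable by (iii), and (2) follows from (ii). For (3), note that
\[
\Pi^+\otimes_BU=\varinjlim_i\,(J\otimes B_i)\otimes_{B_i}U=\varinjlim_i\,J\otimes U.
\]
If $u\neq0$, then by (i) some element of $R$ takes $v_i\otimes u$ to a vector $x\otimes u\neq0$. So $v\otimes u$ is nonzero in the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\Pi$ from Theorem \ref{thm:self} and Proposition \ref{prop:bimod}. Let $S$ be a subrepresentation of $\Phi(U)$, and put $U'=\{u\in U:v\otimes u\in S\}$. This is a submodule because $vB\subset Rv$. By Proposition \ref{prop:bimod}(2), any $w\in S$ can be written as $\sum_js_jr_jw$ with $r_jw\in S\cap(v\otimes U)$. So $S$ is generated by $v\otimes U'$, that is, $S$ is the image of $\Phi(U')$.

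Apply this to the kernel of $\Phi(U_1)\to\Phi(U_2)$, where $U_1\subset U_2$. By Proposition \ref{prop:bimod}(3) the kernel is zero. So $\Phi$ is exact, and it is faithful for the same reason. Part (2) of the theorem follows. Finally, the graph of a $G$-map $f:\Phi(U_1)\to\Phi(U_2)$ is $\Phi(U')$ for a submodule $U'\subset U_1\oplus U_2$. As $\Phi$ is exact and faithful, $U'\to U_1$ is bijective. So $U'$ is the graph of a map of $B$-modules which induces $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:borel}]
Let $B=\bigotimes_{i\in\N}M_2(k)$. It acts on the vector space with basis $\{0,1\}^\N$, the $i$th factor acting on the $i$th digit. Let $U_\xi$ be the span of the sequences which differ from $\xi$ in finitely many places. This is a simple $B$-module. Consider the idempotents of $B$ which project onto the sequences with the same first $m$ digits as $\xi$, for $m\geq1$. The only vectors fixed by all of them are the multiples of $\xi$. So $\Hom_B(U_\xi,U_{\xi'})$ is $k$ if $\xi\in U_{\xi'}$, and zero otherwise.

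Put $\pi_\xi=\Phi(U_\xi)$ and $v_\xi=v\otimes\xi$. Then $\pi_\xi$ is irreducible with scalar endomorphisms, hence absolutely irreducible, and the isomorphisms are as stated. Given $a\in R$, Proposition \ref{prop:bimod} provides finitely many $b_j\in B$ such that $av_\xi=0$ if and only if all $b_j\xi=0$. This depends on finitely many digits of $\xi$, so the family is continuous. By Kolmogorov's zero-one law, any Borel isomorphism invariant is constant on a set of $\xi$ of full measure. But each isomorphism class has measure zero.
\end{proof}

\begin{rmk}\label{rmk:ss}
The vector $v\otimes u$ satisfies every relation over $R$ that $v_0$ does. For $\GL_2(F)$ and $\GL_3(\Q_p)$ we may take for $X$ the inflation of a basic representation, and for $v_0$ a nonzero vector in $\varepsilon(\sigma)$. Then every irreducible $\Phi(U)$ is a quotient of $V_\sigma/(T_1,\dots,T_{n-1})V_\sigma$, so it has a supersingular Hecke eigenvalue. For any $G$, the space $v\otimes U$ is fixed by an open subgroup, so $\Phi(U)$ is nonadmissible when $U$ is infinite-dimensional.
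\end{rmk}

\section{Admissible representations of $\GL_2$}\label{sec:adm}

In this section $p>2$, $F\neq\Q_p$, $G=\GL_2(F)/\varpi^\Z$, and $R=k[G]$. Let $K=\GL_2(\cO)$, with Iwahori subgroup $I$ and pro-$p$ Iwahori subgroup $I_1$. Let $H_n$ be $K$ for $n$ even, and the normalizer of $I$ in $G$ for $n$ odd. Then $G$ is the amalgam $H_0*_IH_1$. A \emph{type} is an irreducible representation of $H_0$ or of $H_1$. There are finitely many types. Let $\mathcal S$ be the set of isomorphism classes of irreducible admissible supersingular representations of $G$. We use three known results.
\begin{enumerate}
\item[(G1)] For each weight $\sigma$, some $\pi\in\mathcal S$ contains $\sigma$ and a second weight, whose $I_1$-invariant lines are exchanged by $H_1$ \cite[\S6]{Paskunas}. Hence every type embeds in some $\pi\in\mathcal S$.
\item[(G2)] No $\pi\in\mathcal S$ is finitely presented. See \cite{Schraen} and \cite[Theorem 1.1]{Wu}, and \cite{Hu} if $F$ has characteristic $p$.
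\item[(G3)] Each $\pi\in\mathcal S$ embeds in an admissible $G$-representation $\Omega$ whose restriction to $K$ is an injective envelope of $\pi|_K$ \cite[Corollary 9.11]{BP}. Then $\Omega$ is injective for $I$, and also for $H_1$ since $p>2$.
\end{enumerate}

\subsection{A quiver of supersingular representations}

For $\pi\in\mathcal S$, define finite-dimensional subspaces by $D_{-1}=\pi^{I_1}$ and $D_n=k[H_n]D_{n-1}$ for $n\geq0$. Note that $D_0$ contains every type which embeds in $\pi$. For $n\geq0$ there is a natural surjection
\[
\mu_n:\ind_I^{H_{n+1}}(D_n/D_{n-1})\to D_{n+1}/D_{n-1}.
\]

\begin{lemma}\label{lemma:rel}
Some type $\rho(\pi)$ embeds in $\ker\mu_n$ for infinitely many $n$.
\end{lemma}
\begin{proof}
Otherwise $\mu_n$ is injective for all $n\geq n_0$, for some $n_0$. Let $V$ be the universal $G$-representation with an $H_{n_0}$-map $D_{n_0}\to V$ whose restriction to $D_{n_0-1}$ is $H_{n_0-1}$-equivariant. It is finitely presented and maps to $\pi$. Let $D'_{n_0-1}\subset D'_{n_0}$ be the images of these two spaces, and put $D_n'=k[H_n]D'_{n-1}$ for $n>n_0$. Then $V=\bigcup_n D'_n$. By induction $D_n'\to D_n$ is bijective, because $D'_{n+1}/D'_{n-1}$ is a quotient of the source of $\mu_n$. So $V\cong\pi$, contrary to (G2).
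\end{proof}

Fix such a type $\rho(\pi)$ for each $\pi$. Make $\mathcal S$ into a quiver, with one arrow $\pi\to\pi'$ whenever $\rho(\pi)$ embeds in $\pi'$. Loops are allowed.

\begin{prop}\label{prop:quiver}
Let $\Gamma$ be a finite subquiver of $\mathcal S$, with vertices $\pi_i$. There is a fully faithful functor $\Lambda_\Gamma$ from representations $U=(U_i,U_a)$ of $\Gamma$ to $G$-representations such that
\begin{enumerate}
\item $\Lambda_\Gamma(U)$ is irreducible if and only if $U$ is simple, and it is then supersingular;
\item $\Lambda_\Gamma(U)$ is admissible if and only if $U$ is finite-dimensional; and
\item if $U_i\neq0$, then every type which embeds in $\pi_i$ embeds in $\Lambda_\Gamma(U)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Omega_i$, $D_n^i$ and $\rho_i$ be the objects attached to $\pi_i$. The $\pi_i$ are absolutely irreducible and pairwise nonisomorphic. By the density theorem there is $\ell\geq3$ such that each element of $\prod_i\End_k(D_0^i)$ is induced by a linear combination of words of length at most $\ell$ in $H_0\cup H_1$. Choose $n_i>\ell$ and an embedding of $\rho_i$ in the kernel of $\mu_{n_i}$ for $\pi_i$. Put $H(i)=H_{n_i+1}$.

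For an arrow $a:i\to j$ of $\Gamma$, choose an embedding $\iota_a:\rho_i\to\pi_j$. By (G3) it extends to an $H(i)$-map
\[
\theta_a:\ind_I^{H(i)}(D^i_{n_i}/D^i_{n_i-1})\to\Omega_j.
\]
Restrict $\theta_a$ to $D^i_{n_i}/D^i_{n_i-1}$. Since $D^i_{n_i}\cap\Omega_i^{I_1}\subset D^i_{n_i-1}$, the resulting map $D^i_{n_i}\to\Omega_j$ extends to an $I$-map $\vartheta_a:\Omega_i\to\Omega_j$ which kills $\Omega_i^{I_1}$. For $H\in\{H_0,H_1\}$, define an $I$-endomorphism of $\Omega_U=\bigoplus_i\Omega_i\otimes U_i$ by
\[
\phi_H=1+\sum_{a:i\to j,\ H(i)=H}\vartheta_a\otimes U_a.
\]
The sum kills the $I_1$-invariants, so it lowers the $I_1$-socle filtration and is locally nilpotent. Thus $\phi_H$ is invertible. Let $h\in H$ act on $\Omega_U$ by $h*w=\phi_H^{-1}h\phi_Hw$. The two new actions agree on $I$. So they define a smooth action of $G$, functorial in $U$, which we use from now on.

Both maps $\phi_H$ are the identity on $D^i_{n_i-1}\otimes U_i$, and for $H\neq H(i)$ the map $\phi_H$ is the identity on $D^i_{n_i}\otimes U_i$. Hence the old and new actions of $H_s$ on $D_s^i\otimes U_i$ agree for all $s\leq n_i$. In particular, words of length at most $\ell$ act on
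\[
D_U=\bigoplus_iD_0^i\otimes U_i
\]
as before. Moreover $\phi_K$ is a $K$-isomorphism from the new action to the old one, so $\soc_K\Omega_U=\bigoplus_i\soc_K\pi_i\otimes U_i\subset D_U$.

We claim that any subrepresentation $S\subset\Omega_U$ satisfies $S\cap D_U=D_{U'}$ for a subrepresentation $U'$ of $U$. By the choice of $\ell$, we have $S\cap D_U=\bigoplus_i D_0^i\otimes U_i'$ for subspaces $U'_i\subset U_i$. Let $u\in U_i'$. By induction on $s$, $D^i_s\otimes u\subset S$ for $s\leq n_i$. Take a nonzero $y=\sum_l[h_l,w_l]$ in $\rho_i$, where $h_l\in H(i)$ and $w_l\in D^i_{n_i}$. As $\mu_{n_i}(y)=0$, the vector $d=\sum_lh_lw_l$ of $\pi_i$ lies in $D^i_{n_i-1}$. Then $S$ contains
\begin{align*}
\sum_lh_l*(w_l\otimes u)&=\phi_{H(i)}^{-1}\Big(d\otimes u+\sum_a\theta_a(y)\otimes U_au\Big)\\
&=d\otimes u+\sum_a\iota_a(y)\otimes U_au,
\end{align*}
where $a$ runs over the arrows starting at $i$. These arrows have distinct targets $j$, and $0\neq\iota_a(y)\in D_0^j$. So $U_au\in U_j'$, which proves the claim.

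Let $\Lambda_\Gamma(U)$ be the subrepresentation of $\Omega_U$ generated by $D_U$. It has the same $K$-socle as $\Omega_U$. Parts (2) and (3) follow, as does faithfulness. A nonzero subrepresentation meets the socle, so by the claim $\Lambda_\Gamma(U)$ is irreducible when $U$ is simple. If $U'$ is a nonzero proper subrepresentation of $U$, then $\Lambda_\Gamma(U')$ is nonzero and has a smaller socle. The Hecke operator of a weight is given by words of length at most $3$. So it acts on the socle as it does for the $\pi_i$, that is, nilpotently. This proves (1).

Finally, let $f:\Lambda_\Gamma(U)\to\Lambda_\Gamma(U'')$ be a $G$-map. By the claim, its graph meets $D_{U\oplus U''}$ in $D_{U'}$ for some $U'\subset U\oplus U''$. Looking at $K$-socles, we see that $U'\to U$ is bijective. So $U'$ is the graph of a morphism $U\to U''$, and this morphism induces $f$ on the generating subspace $D_U$.
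\end{proof}

\subsection{Many cycles}

A first application of Proposition \ref{prop:quiver} shows that $\mathcal S$ contains the quivers that we need.

\begin{lemma}\label{lemma:cycles}
For every $g$, the quiver $\mathcal S$ has distinct vertices $\pi'_1,\dots,\pi'_s,\pi_0,\dots,\pi_g$, for some $s\geq1$, with arrows $\pi_1'\to\dots\to\pi_s'$ and $\pi'_s\to\pi_l\to\pi_1'$ for $0\leq l\leq g$.
\end{lemma}
\begin{proof}
The set of successors of $\pi$ depends only on $\rho(\pi)$, and is nonempty by (G1). So the set of vertices which can be reached from $\pi$ by a path of positive length takes finitely many values as $\pi$ varies. Let $\mathcal S_0$ be a minimal value. Then $\mathcal S_0$ is closed under taking successors, and each of its vertices can be reached from each other one. In particular it contains an oriented cycle $\Gamma$.

The representations of $\Gamma$ with one-dimensional spaces and invertible maps are simple, and fall into infinitely many isomorphism classes. By Proposition \ref{prop:quiver} they give infinitely many elements of $\mathcal S$. Fix a vertex $\pi$ of $\Gamma$. By Proposition \ref{prop:quiver}(3), all of these elements are successors of $\pi$. Infinitely many of them have the same type $\rho$, and hence a common successor $\pi_1'\in\mathcal S_0$. Take a shortest path from $\pi_1'$ to $\pi_s'=\pi$, and choose $\pi_0,\dots,\pi_g$ among those elements and off this path.
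\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adm}]
Let $a_0=1,a_1,\dots,a_g$ generate $A$, and let $\Gamma$ be the quiver of Lemma \ref{lemma:cycles}. To an $A$-module $U$ attach the following representation of $\Gamma$. Place $U$ at each $\pi_j'$, with identity maps along the path. Place $a_lU$ at $\pi_l$, with the map $a_l:U\to a_lU$ followed by the inclusion $a_lU\subset U$.

Because $a_0=1$, a morphism between two such representations is given by a single linear map commuting with the $a_l$. So this functor is fully faithful. For the same reason, a subrepresentation has the same subspace $U'$ at every $\pi_j'$, and $U'$ is an $A$-submodule. Its space at $\pi_l$ lies between $a_lU'$ and $U'\cap a_lU$, so it is determined when $U'$ is $0$ or $U$. Hence the representation of $\Gamma$ is simple if and only if $U$ is. It is finite-dimensional if and only if $U$ is. We obtain $\Lambda$ by composing with $\Lambda_\Gamma$ and inflating to $\GL_2(F)$.
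\end{proof}

\end{document}
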